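\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{observation}[equation]{Observation}
\newtheorem{definition}[equation]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\SPS}{\Sigma\Pi\Sigma}
\newcommand{\core}{\mathsf{Core}}
\newcommand{\val}{\mathsf{Val}}

\title{Polynomial time reconstruction of depth-$3$ circuits\\ of bounded top fan-in over small finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we give a polynomial time reconstruction algorithm for depth-$3$ arithmetic circuits of bounded top fan-in over every fixed finite field. More precisely, fix $k$ and $q$, and let $f$ be an $n$-variate polynomial that is a sum of $k$ products of at most $d$ affine forms over $\F_q$. Given black-box access to $f$, our randomized algorithm runs in time $(nd)^{O(1)}$ and writes $f$ as a sum of $O(1)$ products of affine forms, divided by one such product. This expression can be converted to a depth-$3$ circuit of polynomial size over a small extension of $\F_q$.

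All earlier algorithms that we know of take quasi-polynomial time in the worst case, even when $k=q=2$.

The proof studies how the gates respond to the substitution $\x\mapsto \x+t(\x^q-\x)$. Gates that respond differently are separated using linear algebra. Gates that respond alike vanish to congruent orders at all points of $\F_q^n$, and we recover their structure from the quantitative idempotent theorem of Green and Sanders.
\end{abstract}

\section{Introduction}

In the reconstruction problem for a class of arithmetic circuits, we may evaluate an unknown circuit from the class at points of our choice, and we must find a small circuit for the same polynomial. This is the algebraic version of exact learning with membership queries. One of the simplest classes for which the problem is not understood is that of $\SPS(k)$ circuits with constant $k$. Such a circuit computes
\[
f \;=\; T_1+\cdots+T_k,
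\]
where each gate $T_a$ is a product of at most $d$ affine forms in $n$ variables. For $k=1$, this is black-box factorization, which takes randomized polynomial time~\cite{KT90}. Identity testing takes deterministic polynomial time for every constant $k$, over every field~\cite{SS12}.

\subsection*{Reconstruction of $\SPS(k)$ circuits}

Shpilka~\cite{Shp09} gave an algorithm for $k=2$ over finite fields, with running time quasi-polynomial in $n$, $d$ and the size of the field. Karnin and Shpilka~\cite{KS09} handled every constant $k$, in time polynomial in $n$ and quasi-polynomial in $d$ and the size of the field. They output a \emph{generalized} circuit, in which a gate may contain an arbitrary polynomial in a few linear forms. Over a fixed finite field, this has remained the best algorithm for general $k$.

For $k=2$, Sinha~\cite{Sin22} made the dependence on $q$ polylogarithmic, and considered the question of a fully polynomial time algorithm. He obtained one when the forms outside the gcd of the two gates have rank $\Omega(\log^3 d)$. For smaller rank, his algorithm takes time $(nd^{\log^3 d}\log q)^{O(1)}$, and its output may have quasi-polynomial size. Recently, Saraf and Shringi~\cite{SS25} gave a quasi-polynomial time algorithm for $k=3$ over $\mathbb{R}$ and $\mathbb{C}$. Saraf, Shringi and Varadarajan~\cite{SSV25} did so for every constant $k$, over these fields and over finite fields of large characteristic. Polynomial time is known for special cases such as multilinear circuits~\cite{BSV21}.

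\paragraph{On the source of the quasi-polynomial running time :}
The algorithms over finite fields treat parts of the circuit that have low rank by dense interpolation. In characteristic $p$, the threshold for ``low'' cannot be a constant. If $U$ is a space of linear forms over $\F_2$, then $L_U(y)=\prod_{u\in U}(y+u)$ is additive in $y$. Hence
\begin{equation}\label{eq:additive}
L_U(y)+L_U(z)+L_U(y+z)\;=\;0
\end{equation}
is an identity of degree $d=|U|$ and rank about $\log d$ (see~\cite{KS07}). A polynomial of degree $d$ in $\log d$ variables may have $d^{\Theta(\log d)}$ monomials. There are also $d^{\Theta(\log d)}$ choices for $U$ inside a space of dimension $2\log d$. So neither interpolation nor exhaustive search is fast enough.

\subsection*{Our Contribution}

We give a polynomial time algorithm for all constants $k$ and $q$, with no assumption on the rank.

\begin{theorem}\label{thm:main}
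Fix a finite field $\F_q$ and an integer $k$. There are a constant $K=K(k,q)$ and a randomized algorithm with the following property. The input is $n$, $d$ and black-box access to a polynomial $f\in\F_q[x_1,\dots,x_n]$ computed by a $\SPS(k)$ circuit over $\F_q$ with gates of degree at most $d$. The algorithm runs in time $(nd)^{O_{k,q}(1)}$. With probability at least $2/3$, it outputs products of affine forms $H,T'_1,\dots,T'_K$ over $\F_q$, each of degree $O_{k,q}(d)$, such that
\[
f\;=\;(T'_1+\cdots+T'_K)/H.
\]
\end{theorem}

As in earlier work, queries are made over an extension of $\F_q$ of size $(nd)^{O(1)}$. The division can be removed by a standard argument.

\begin{corollary}\label{cor:main}
In the setting of Theorem~\ref{thm:main}, one can find in randomized polynomial time a $\SPS$ circuit for $f$, of top fan-in and formal degree $O_{k,q}(d^2)$, over an extension of $\F_q$ of size $(nd)^{O_{k,q}(1)}$.
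\end{corollary}

Like the algorithm of~\cite{KS09}, ours is improper: the output need not be a $\SPS(k)$ circuit. It also needs $q$ to be fixed, so it does not subsume the results of~\cite{Sin22,SSV25} over large fields.

The proof draws on several known ideas. Our main operator is an affine version of the total Steenrod power, and Lemma~\ref{lem:serre} is a truncated form of a theorem of Serre~\cite{Ser65}. Decomposing a linear differential system through the matrices that commute with it is the eigenring method of Singer~\cite{Sing96}. Choosing a scale at which the gates form well separated clusters goes back to~\cite{KS09}, with a different notion of distance. The orders to which product gates vanish at points of $\F_q^n$ were used for lower bounds by Grigoriev and Karpinski~\cite{GK98} and by Kumar and Saptharishi~\cite{KS15}.

\section{An overview of the proof}

The proof is an induction on $k$, with three steps.
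\begin{enumerate}
\item Write $f=\sum_\mu c_\mu N_\mu$, where each $c_\mu$ has fewer than $k$ gates and each $N_\mu$ is a sum of a special kind that we call \emph{tight}.
\item Obtain black boxes for the $c_\mu$ and the $N_\mu$, up to linear factors.
\item Reconstruct tight sums directly.
\end{enumerate}

\paragraph{Gates are eigenvectors :}
An affine form over $\F_q$ satisfies $\ell(\x^q)=\ell(\x)^q$. So the substitution $\x\mapsto\x+t(\x^q-\x)$ multiplies a gate $T$ by a series $w(T)$. The coefficient of $t^j$ in $w(T)$ has degree $O(j)$, however large the degree of $T$ is. The low order coefficients of $f(\x+t(\x^q-\x))$ are therefore combinations of the $k$ gates with coefficients of low degree. We can find the low degree relations among them, and these relations form a kind of linear differential system.

\paragraph{Separating the gates :}
Projecting onto one gate is a symmetry of this system. It is given by a matrix $E$ of low degree rational functions. The value of $E$ at a point $\x$ determines $E$ along the line from $\x$ to $\x^q$, and we also know that $E(\x^q)$ is the entrywise $q$-th power of $E(\x)$. Together, these facts leave only $O(1)$ candidates for $E(\x)$. List recovery then gives a black box for the projection of $f$.

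\paragraph{Gates that cannot be separated :}
This fails for gates whose series agree up to an order $J$ comparable to the degree, as happens in~\eqref{eq:additive}. These are the tight sums. The ratio of two such gates vanishes at every $\F_q$-point to an order divisible by $J$. Dividing this order by $J$ gives an integer valued function of bounded Fourier $\ell_1$-norm. By the idempotent theorem, the ratio is built from $O(1)$ polynomials like $L_U(y)$. We then locate the subspaces $U$ among the linear factors of a suitable coefficient of the tight sum.

\section{Notation}

\begin{itemize}
\item The characteristic of $\F_q$ is $p$, and $\K=\F_q(\x)$. We treat $k$ and $q$ as constants. All black boxes are evaluated over one extension $\F$ of $\F_q$, whose size is a sufficiently large polynomial in $nd$.

\item A \emph{form} is a non-constant affine polynomial over $\F_q$. A \emph{term} is a rational function $T=c\prod_\ell \ell^{e_\ell}$, where $c\in\F_q^*$, the $\ell$ are pairwise non-proportional forms, and $e_\ell\in\mathbb{Z}$. Its \emph{height} is $\|T\|=\sum_\ell|e_\ell|$.

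\item For a nonzero rational function $h$, we obtain $\core(h)$ by deleting all forms from the factorization of $h$. It is defined up to a scalar. The core of a sum of terms is a polynomial.

\item A \emph{spanning set} for $f$ is a set of $O(1)$ terms whose $\F_q$-span contains $f$.

\item A black box for $h$ is only required to compute a fixed nonzero multiple of $h$. It may be randomized, with exponentially small error.

\item Our algorithms make $O(1)$ \emph{guesses}, each from a set of polynomial size. We say that an algorithm \emph{finds} an object if it runs in polynomial time and, given the right guesses, produces the object with probability $\Omega(1)$. At the end we shall try all guesses and test the results.
\end{itemize}

We use black-box factorization throughout.

\begin{theorem}[\cite{KT90}, see also \cite{Kal95}]\label{thm:KT}
Given a black box for a polynomial in $\F[\x]$ of degree at most $\Delta$, where $|\F|$ is at least a suitable polynomial in $n\Delta$, one can compute black boxes for its irreducible factors, together with their multiplicities, in randomized time $\mathrm{poly}(n,\Delta,\log|\F|)$.
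\end{theorem}

In particular, we can list the forms that divide a polynomial and get a black box for its core.

\subsection*{The operator}

For a rational function $h$, define
\[
\cP h\;:=\;h\big(\x+t(\x^q-\x)\big)\;=\;\sum_{j\ge0}P_j(h)\,t^j,
\]
where $\x^q=(x_1^q,\dots,x_n^q)$. The map $\cP$ is a ring homomorphism. On polynomials, $P_j$ raises the degree by at most $(q-1)j$. For a term $T=c\prod\ell^{e_\ell}$, we have
\[
w(T)\;:=\;\frac{\cP T}{T}\;=\;\prod_\ell\big(1+t(\ell^{q-1}-1)\big)^{e_\ell}.
\]
The coefficient of $t^j$ in $w(T)$ is a polynomial of degree at most $(q-1)j$. The next lemma is a converse.

\begin{lemma}\label{lem:serre}
Let $\rho\in\F(\x)$ be nonzero, and suppose that the coefficients of $\cP\rho/\rho$ modulo $t^J$ are polynomials. Let $\pi$ be an irreducible polynomial, not proportional to a form, that occurs in $\rho$ with exponent $e\neq0$. If $p^\nu$ is the largest power of $p$ dividing $e$, then $p^\nu\deg\pi\ge J$.
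\end{lemma}

\begin{proof}
Passing to a factor of $\pi$ over $\overline{\F}_q$, we may assume that $\pi$ is absolutely irreducible. We first show that $\pi$ does not divide $\cP\pi$. If it did, its zero set $Z$ would be closed under applying $\phi_t(z)=(1-t)z+tz^q$ to all coordinates, for each $t\in\overline{\F}_q$.

Every $q$-linearized polynomial $\phi$ with $\phi(1)=1$ is a composition of such maps. Indeed, suppose $\deg\phi>1$. If $\phi$ is inseparable, it factors through $\phi_1$. Otherwise it has a nonzero root $\alpha$, necessarily outside $\F_q$, and it factors through the $\phi_t$ that vanishes at $\alpha$. Now use induction on the degree.

Let $\x\in Z$, and let $\y$ lie in the smallest affine subspace defined over $\F_q$ that contains $\x$. The assignment $1\mapsto1$, $x_i\mapsto y_i$ extends to an $\F_q$-linear map on the span of $1,x_1,\dots,x_n$. Any such map is given by a linearized polynomial, so $\y\in Z$. Thus $Z$ is a finite union of affine subspaces defined over $\F_q$. This makes $\pi$ proportional to a form, a contradiction.

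Hence there is a least $j\le\deg\pi$ for which the coefficient of $t^j$ in $\cP\pi/\pi$ has a pole along $\pi$. The first such pole stays at order $j$ when we raise the series to a power prime to $p$. It moves to order $jp^\nu$ when we raise the series to the power $p^\nu$. The other factors of $\rho$ contribute a series with constant term $1$ and no poles along $\pi$. So $jp^\nu\ge J$.
\end{proof}

\begin{definition}[Tight sums]
A nonzero sum $B_1+\cdots+B_r$ of $r\le k$ terms is \emph{$(M,J)$-tight} if, for all $a$ and $b$, we have $w(B_a)\equiv w(B_b)\pmod{t^J}$ and $\|B_a/B_b\|\le MJ$.
\end{definition}

\section{Splitting a sum of terms}\label{sec:split}

The goal of this section is the following lemma.

\begin{lemma}[Splitting]\label{lem:split}
There is a constant $M$ for which the following holds. Let $f=T_1+\cdots+T_k$ be a nonzero polynomial, where the $T_a$ are terms of height at most $\Delta$. Either this sum is $(M,1)$-tight, or $f=\sum_{\mu=1}^m c_\mu N_\mu$ with $m\le k$, where
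\begin{enumerate}
\item each $\core(c_\mu)$ is a sum of at most $k-1$ terms of height at most $\Delta$;
\item each $N_\mu$ is an $(M,J)$-tight sum, for some $J\le2\Delta$;
\item from a black box for $f$, we can find black boxes for $\core(c_\mu)$ and $\core(N_\mu)$, and terms $S_\mu$ of height $O(\Delta)$, such that $c_\mu N_\mu$ is proportional to $S_\mu\,\core(c_\mu)\,\core(N_\mu)$.
\end{enumerate}
\end{lemma}

\subsection{Choosing the scale}

Define constants by $\Gamma_0=1$ and
\[
\Gamma_i\;=\;k^2\,2^{k+1}(q+1)(k^2+2)\,(4kq\,\Gamma_{i-1})^{2k},
\]
and put $M=4\Gamma_k$. Let $D=\max_{a,b}\|T_a/T_b\|\le2\Delta$. If $D<\Gamma_k$, the sum is $(M,1)$-tight, so assume $D\ge\Gamma_k$.

A \emph{clustering of order $i$} consists of an integer $\delta\ge D/(2\Gamma_k)$ with $J:=\Gamma_i\delta\le D$, and factorizations $T_a=s_aB_a$, such that each $s_a$ is a product of at most $\delta$ forms and the series $w(B_a)$ take at most $i$ values modulo $t^J$. Taking $s_a=1$ and $\delta=\lfloor D/\Gamma_k\rfloor$ gives a clustering of order $k$.

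Fix a clustering of the least possible order $i\ge1$. We say that $a$ and $b$ are in the same \emph{cluster} if $w(B_a)\equiv w(B_b)\pmod{t^J}$. Set
\[
\gamma=\Gamma_{i-1},\quad \theta=4k\gamma,\quad G=q\theta,\quad \kappa=kG^k\delta,\quad J_0=(k^2+2)\kappa,\quad \lambda^*=k2^{k+1}(q+1)J_0 .
\]
The constants $\Gamma_i$ were chosen so that $J=G^k\lambda^*$.

\begin{observation}\label{obs:merge}
Let $\delta'\ge\delta$ and $2\gamma\delta'\le J$. If a term $\rho$ of height at most $\delta'$ satisfies $w(\rho B_a)\equiv w(B_b)\pmod{t^{2\gamma\delta'}}$, then $a$ and $b$ are in the same cluster.
\end{observation}

\begin{proof}
Suppose not, and write $\rho=\rho_1/\rho_2$ as a quotient of products of forms. Replace $(s,B)$ by $(s\rho_2,B/\rho_2)$ throughout the cluster of $a$, and by $(s\rho_1,B/\rho_1)$ throughout the cluster of $b$. This gives a clustering of order $i-1$ with parameter $2\delta'$, contrary to the choice of $i$.
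\end{proof}

For each cluster, consider the tensor $\tau=\sum_a s_a\otimes B_a\in\K\otimes_{\F_q}\K$, where $a$ ranges over the cluster. Let $\mathcal N$ be the smallest $\F_q$-space with $\tau\in\K\otimes\mathcal N$. Choose linear functionals $\xi_\mu$ on the span of these $B_a$ that restrict to a basis of the dual of $\mathcal N$. Let $\{N_\mu\}$ be the dual basis of $\mathcal N$, and put $c_\mu=\sum_a\xi_\mu(B_a)s_a$. Then $\tau=\sum_\mu c_\mu\otimes N_\mu$. Summing over the clusters, we get
\[
f\;=\;\sum_{\mu=1}^m c_\mu N_\mu,\qquad 1\le m\le k.
\]
Within a cluster, the $c_\mu$ are linearly independent over $\F_q$, and so are the $N_\mu$. Each $c_\mu$ is a polynomial of degree at most $\delta$.

We can arrange that each $c_\mu$ involves at most $k-1$ of the $s_a$. This is automatic unless one cluster contains all the gates. In that case the $B_a$ are not all proportional, since otherwise $D\le2\delta$. Say $B_1$ and $B_2$ are not proportional. The functionals that kill $B_1$, together with those that kill $B_2$, span all functionals. So we may choose the $\xi_\mu$ from among them.

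Dividing $c_\mu$ by its linear factors leaves terms of height at most $2\delta\le\Delta$, which proves item 1 of Lemma~\ref{lem:split}. Item 2 holds since $\|B_a/B_b\|\le D+2\delta\le MJ$.

\subsection{Stable subspaces}

Let $w_\mu$ be the series $w(B_a)$ for a fixed $a$ in the cluster of $\mu$. Then $\cP N_\mu\equiv w_\mu N_\mu\pmod{t^J}$. For $y\in\K^m$, let $\tilde P_jy$ be the coefficient of $t^j$ in $(w_\mu\,\cP y_\mu)_\mu$. With $N=(N_\mu)_\mu$, we have
\begin{equation}\label{eq:twist}
P_j\big(y\cdot N\big)\;=\;(\tilde P_jy)\cdot N\qquad\text{for } j<J.
\end{equation}
If $y$ is a vector of polynomials of degree at most $\lambda$, and $j<\theta\lambda$, then $\tilde P_jy$ has degree at most $G\lambda$.

\begin{lemma}\label{lem:stable}
Let $\delta\le\lambda\le J/\theta$. Let $\cK\subseteq\K^m$ be spanned by polynomial vectors $y$ of degree at most $\lambda$, each of which satisfies $\tilde P_jy\in\cK$ for all $j<\theta\lambda$. Then $\cK$ has a basis of vectors in $\F_q^m$, each supported on a single cluster.
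\end{lemma}

\begin{proof}
Since $\cP$ is a ring homomorphism, $\tilde P_j$ maps all of $\cK$ into $\cK$ for $j<\theta\lambda$. Let $y$ be a vector of the reduced echelon basis of $\cK$, with pivot $\mu$. Comparing pivot coordinates gives $w_\nu\,\cP y_\nu\equiv w_\mu y_\nu\pmod{t^{\theta\lambda}}$ for all $\nu$.

Suppose $\rho=y_\nu\ne0$. Then $\cP\rho/\rho\equiv w_\mu/w_\nu$, which has polynomial coefficients. By Cramer's rule, the numerator and denominator of $\rho$ have degree at most $k\lambda<\theta\lambda$. So Lemma~\ref{lem:serre} shows that $\rho$ is a term, of height at most $2k\lambda$. By Observation~\ref{obs:merge} with $\delta'=2k\lambda$, the indices $\mu$ and $\nu$ are in the same cluster.

It follows that $w(\rho)\equiv1\pmod{t^{\theta\lambda}}$. As a rational function of $t$, the series $w(\rho)$ has degree at most $2k\lambda<\theta\lambda$. Hence $w(\rho)=1$. Setting $t=1$ gives $\rho^{q-1}=1$, so $\rho\in\F_q$.
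\end{proof}

We apply this lemma twice.

\begin{lemma}\label{lem:norel}
There is no nonzero polynomial vector $y$ of degree at most $\lambda^*$ with $y\cdot N=0$.
\end{lemma}

\begin{proof}
Let $\cK_r$ be the $\K$-span of all such relations of degree at most $G^r\lambda^*$. If $\cK_0\neq0$, then $\cK_r=\cK_{r+1}$ for some $r<m$. By~\eqref{eq:twist}, Lemma~\ref{lem:stable} applies to $\cK_r$ with $\lambda=G^r\lambda^*$. It gives an $\F_q$-linear relation among the $N_\mu$ of one cluster, which is impossible.
\end{proof}

\begin{lemma}\label{lem:frame}
There are polynomials $g_1=f,g_2,\dots,g_m$, each obtained from $f$ by applying fewer than $k$ operators $P_j$ with $j<J$, such that $g=CN$. Here $C\in\K^{m\times m}$ is invertible, its entries are polynomials of degree at most $\kappa/k$, and its first row is $c=(c_\mu)_\mu$.
\end{lemma}

\begin{proof}
Start with the row $c$. Suppose we have $r+1$ independent rows of degree at most $G^r\delta$. If some $\tilde P_jy$, with $y$ a row and $j<\theta G^r\delta$, lies outside their span, add it as a new row. When this process stops, Lemma~\ref{lem:stable} applies to the span $\cK$ of the rows. If $\cK\neq\K^m$, then some nonzero vector in $\F_q^m$, supported on one cluster, is orthogonal to $\cK$ and hence to $c$. This contradicts the independence of the $c_\mu$ in that cluster. So there are $m$ rows, and the lemma follows from~\eqref{eq:twist}.
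\end{proof}

\subsection{Black boxes for the pieces}

The algorithm guesses $m$, $\delta$, $i$ and the operators in Lemma~\ref{lem:frame}. Interpolation in $O(1)$ auxiliary variables then gives black boxes for all the $g_b$ and $P_j(g_b)$, with a common scalar that will play no role. Let $W=\mathrm{diag}(w_\mu)$ and
\[
\Pi\;=\;\cP(C)\,W\,C^{-1}\;=\;\sum_j\Pi_jt^j,\qquad\text{so that}\qquad \cP g\equiv\Pi g\pmod{t^J}.
\]
We need two auxiliary lemmas, which are proved in Appendix~\ref{sec:appendix}.

\begin{lemma}[Relations on a generic subspace]\label{lem:generic}
Suppose $N_1,\dots,N_m\in\F_q[\x]$ satisfy no nontrivial linear relation with polynomial coefficients of degree at most $m2^m\lambda$. Let $\y_0,\dots,\y_{m+1}$ be vectors of indeterminates. Then the polynomials $N_\mu(\y_0+\sum_{l\ge1}s_l\y_l)$ satisfy no nontrivial linear relation with coefficients in $\F_q(\y)[\mathbf s]$ of degree at most $\lambda$ in $\mathbf s$.
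\end{lemma}

\begin{lemma}[From lists to black boxes]\label{lem:lists}
Let $h\in\F(\x)$ have coprime numerator and denominator of degree $O(\Delta)$. Suppose that a polynomial time procedure, on a uniformly random $\x\in\F^n$, outputs a list of $O(1)$ values that contains $h(\x)$ with probability at least $0.99$. Then we can find black boxes for the numerator and the denominator of $h$.
\end{lemma}

\begin{claim}\label{clm:transport}
For a random $\x\in\F^n$, with probability at least $0.99$, the matrix $C(\x)$ is defined and invertible, $N(\x)$ is defined, and we can compute $\Pi(\x)$ modulo $t^{J_0}$ in polynomial time.
\end{claim}

\begin{proof}
Put $\lambda_1=(q+1)J_0$. For $j<J_0$, the matrices $\Pi_jC$ and $(\det C)\Pi_j$ have polynomial entries of degree at most $\lambda_1$.

Choose random $\y_1,\dots,\y_{m+1}\in\F^n$, and restrict to the subspace $\x+\sum s_l\y_l$. We apply Lemmas~\ref{lem:norel} and~\ref{lem:generic} to the $N_\mu$, after clearing their common denominator. They show that, on a generic subspace, the $N_\mu$ have no relation of degree at most $2\lambda_1$. This is certified by a nonzero minor of degree $\Delta^{O(1)}$ in $(\x,\y)$. With probability at least $0.99$, this minor, $\det C(\x)$ and the common denominator at $\x$ are all nonzero.

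For each $j<J_0$ and each $b$, we solve on the subspace the linear system
\[
a_0\cdot P_j(g_b)\;=\;\sum_{b'}a_{b'}\,g_{b'},\qquad \deg a_0,\ \deg a_{b'}\le\lambda_1,\qquad a_0(\mathbf 0)\ne0 .
\]
It has polynomial size since $m\le k$, and it has a solution with $a_0=\det C$. Any solution yields a relation of degree at most $2\lambda_1$ among the $N_\mu$, and this relation must be trivial. That is, $a_0$ times row $b$ of $\Pi_jC$ equals $(a_{b'})_{b'}\,C$. Setting $\mathbf s=\mathbf 0$, we get $\Pi_j(\x)_{bb'}=a_{b'}(\mathbf 0)/a_0(\mathbf 0)$.
\end{proof}

Fix a point $\x$ as in the claim. For a matrix $Z$, let $Z^{(q)}$ be its entrywise $q$-th power. Call $Z\in\F^{m\times m}$ \emph{admissible} if there is a matrix $E_Z(t)=A(t)/b(t)$, with $A$ a polynomial matrix and $b$ a scalar polynomial, both of degree at most $\kappa$, such that $b(0)b(1)\ne0$ and
\[
E_Z(t)\;\equiv\;\Pi(\x)\,Z\,\Pi(\x)^{-1}\pmod{t^{J_0}},\qquad E_Z(1)\;=\;Z^{(q)} .
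\]
For a given $Z$, this is decided by linear algebra. So we can list the admissible matrices by trying all $|\F|^{m^2}$ candidates.

\begin{claim}\label{clm:admissible}
There are at most $q^{m^2}$ admissible matrices. For each $\mu$, one of them satisfies $(Zg(\x))_1=c_\mu(\x)N_\mu(\x)$.
\end{claim}

\begin{proof}
Let $Z_1,\dots,Z_r$ be a maximal linearly independent set of admissible matrices, and let $Z=\sum\zeta_lZ_l$ be admissible. The matrix $E_Z-\sum\zeta_lE_{Z_l}$ vanishes modulo $t^{J_0}$. Its numerator has degree at most $(m^2+1)\kappa<J_0$, so it is zero. At $t=1$, this gives $\sum\zeta_l^qZ_l^{(q)}=\sum\zeta_lZ_l^{(q)}$. The $Z_l^{(q)}$ are independent, so every $\zeta_l$ lies in $\F_q$. This proves the bound.

Let $I_\mu$ be the projection onto coordinate $\mu$, and let $E=CI_\mu C^{-1}$. Its entries have denominator $\det C$ and numerators of degree at most $\kappa$. Since $I_\mu$ commutes with $W$, we have $\cP E=\Pi E\Pi^{-1}$. Since $E$ is defined over $\F_q$, we have $E(\x^q)=E(\x)^{(q)}$, and also $\det C(\x^q)=\det C(\x)^q\ne0$. So $Z=E(\x)$ is admissible, with $E_Z(t)=E(\x+t(\x^q-\x))$. Finally, $Eg=CI_\mu N$ has first coordinate $c_\mu N_\mu$.
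\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:split}, item 3]
By Claims~\ref{clm:transport} and~\ref{clm:admissible} and Lemma~\ref{lem:lists}, we can find black boxes for the numerator and denominator of $c_\mu N_\mu$. We factor them, and the forms that occur give $S_\mu$.

Let $\pi$ be any other irreducible factor, with exponent $e$. Let $Q$ be the least power of $p$ with $Q\deg\pi\ge J$. By Lemma~\ref{lem:serre}, the exponent of $\pi$ in $N_\mu$ is divisible by $Q$. Its exponent in $c_\mu$ is at most $\delta/\deg\pi<Q$. Hence the exponent in $c_\mu$ is $e\bmod Q$, and we can assemble black boxes for both cores.
\end{proof}

\section{Reconstructing a tight sum}\label{sec:tight}

\begin{lemma}[Tight sums]\label{lem:tight}
Let $M$ be a constant, and let $N=B_1+\cdots+B_r$ be $(M,J)$-tight. Given $J$ and a black box for $\core(N)$, we can find a spanning set for $\core(N)$ whose terms have height $O(J)$.
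\end{lemma}

At the cost of a factor $p$ in $M$, we assume that $J$ is a power of $p$. Introduce a new variable $x_0$, and let $\cV$ be the space of homogeneous linear forms over $\F_q$ in $x_0,\dots,x_n$. Put $u_a=(B_a/B_1)(\x/x_0)$. This is a homogeneous term of degree zero and height $O(J)$.

Let $g$ be the homogenization of $\core(N)$. Then $g=\core(u_1+\cdots+u_r)$, it has degree $O(J)$, and interpolation gives a black box for it. It suffices to find a spanning set for $g$ and then set $x_0=1$.

\subsection{The exponents come from a few subgroups}

Let $u$ be one of the $u_a$. For nonzero $v\in\cV$, let $e(v)$ be the exponent of $v$ in $u$. It depends only on the projective class $[v]$, and $\sum_{[v]}e(v)=0$.

\begin{observation}\label{obs:divisible}
For every $b\in\F_q^{n+1}$, the multiplicity $\mathsf{Mult}(b)=\sum_{[v]:\,v(b)=0}e(v)$ is divisible by $J$.
\end{observation}

\begin{proof}
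In the congruence $w(B_a/B_1)\equiv1\pmod{t^J}$, substitute $\x/x_0$ for $\x$ and $\tau x_0^{q-1}/(1+\tau x_0^{q-1})$ for $t$. This gives $\prod_{[v]}(1+\tau v^{q-1})^{e(v)}\equiv1\pmod{\tau^J}$. At the point $b$, the left side is $(1+\tau)^{-\mathsf{Mult}(b)}$. The claim follows since $J$ is a power of $p$.
\end{proof}

\begin{theorem}[{Green and Sanders \cite[Theorem 1.3]{GS08}}]\label{thm:GS}
Let $F$ be an integer valued function on a finite abelian group, and suppose the absolute values of its Fourier coefficients sum to at most $A$. Then $F=\sum_{j=1}^L\pm\mathbf 1_{z_j+H_j}$ for some cosets $z_j+H_j$ of subgroups, with $L\le\exp\exp(O(A^4))$.
\end{theorem}

Let $\chi$ be a nontrivial additive character of $\F_q$. Then $\mathsf{Mult}(b)=\frac1q\sum_{v\ne0}e(v)\chi(v(b))$. So Theorem~\ref{thm:GS} applies to $\mathsf{Mult}/J$ with $A=O(1)$. Let $V_j\subseteq\cV$ be the additive subgroup that annihilates $H_j$ under the pairing $\chi(v(b))$. Comparing Fourier coefficients, we get
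\[
e(v)\;=\;qJ\sum_{j\le L}\pm\,\chi(-v(z_j))\,\frac{\mathbf 1_{V_j}(v)}{|V_j|}\qquad(v\neq0).
\]
We sum this over the multiples of $v$ by $\F_p^*$. The character becomes $p\cdot\mathbf 1[\chi(v(z_j))=1]-1$, and the condition in brackets defines a subgroup of index $1$ or $p$ in $V_j$. Summing again over the multiples by $\F_q^*$, we obtain
\begin{equation}\label{eq:subgroups}
e(v)\;=\;\frac{J}{(p-1)(q-1)}\sum_{V\in\mathfrak V}n_V\,\frac{\mathbf 1_V(v)}{|V|}\qquad(v\ne0).
\end{equation}
Here $\mathfrak V$ is a family of $O(1)$ additive subgroups that is closed under scaling by $\F_q^*$, and the $n_V$ are bounded integers with $n_{cV}=n_V$. We use one family for all the $u_a$, and we include $\{0\}$ in it. Dimensions of subgroups are taken over $\F_p$.

\begin{claim}[Blocks]\label{clm:blocks}
For any prescribed function $R(\cdot)$, there are $B_0=O(1)$ and a partition of $\mathfrak V$ into blocks, permuted by $\F_q^*$, with the following properties. Let $U_\beta$ be the intersection and $W_\beta$ the sum of the subgroups in block $\beta$, and let $R=R(B_0)$. Then $\dim W_\beta/U_\beta\le B_0$, and for $\beta\ne\beta'$,
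\[
\max(\dim U_\beta,\dim U_{\beta'})-\dim(U_\beta\cap U_{\beta'})\;\ge\;R.
\]
\end{claim}

\begin{proof}
Use the metric $\dim(V+V')-\dim(V\cap V')$. Let $b_0=0$ and $b_{j+1}=b_j+2|\mathfrak V|b_j+2R(|\mathfrak V|b_j)$. For each $j$, join the subgroups at distance at most $b_j$. For some $j\le|\mathfrak V|$, the connected components are the same for $b_j$ and $b_{j+1}$. Take these as the blocks, and put $B_0=|\mathfrak V|b_j$. Adding the members of a block along a spanning tree shows that $\dim W_\beta/U_\beta\le B_0$. For $\beta\ne\beta'$, the distance between $U_\beta$ and $U_{\beta'}$ is at least $b_{j+1}-2B_0\ge2R$.
\end{proof}

From now on, ``bounded'' allows a dependence on $B_0$ but not on $R$, and $R$ is sufficiently large compared to all bounded quantities. One block has $U_\beta=0$, and all others have $\dim U_\beta\ge R$.

Let $\varphi_\beta$ be the part of~\eqref{eq:subgroups} that comes from $\beta$, as a function on nonzero vectors. It is supported on $W_\beta$, it is constant on cosets of $U_\beta$, and $\varphi_{c\beta}(cv)=\varphi_\beta(v)$. Its values are bounded integer multiples of $J/((p-1)(q-1)|W_\beta|)$.

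These values are in fact integers, by induction on decreasing $\dim U_\beta$. If $\beta'\ne\beta$ and $\dim U_{\beta'}\le\dim U_\beta$, then $W_{\beta'}$ contains at most a $p^{B_0-R}$ fraction of any coset of $U_\beta$. So every coset other than $\{0\}$ has a nonzero vector outside all such $W_{\beta'}$. At that vector, $\varphi_\beta$ equals $e$ minus values that are already known to be integers.

Put $\sigma_\beta=\max(1,J/|W_\beta|)$, which is a power of $p$. Then $\varphi_\beta$ is $\sigma_\beta$ times a bounded integer valued function. If $\varphi_\beta\ne0$, then $|W_\beta|/J$ is bounded. We discard the blocks for which $\varphi_\beta=0$ for every $u_a$.

\subsection{A polynomial of constant size}

Let $\F_\beta$ be the subfield generated by the scalars that fix the block $\beta$. Then $U_\beta$ and $W_\beta$ are vector spaces over $\F_\beta$. Every element of $\F_\beta^*$ fixes $U_\beta$, and hence fixes $\beta$. Keep one block from each $\F_q^*$-orbit. Since $e=\sum_\beta\varphi_\beta$ over all blocks, up to a scalar we have
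\begin{equation}\label{eq:product}
u\;=\;\prod_{\beta\text{ kept}}\ \ \prod_{v\in(W_\beta\setminus0)/\F_\beta^*}v^{\varphi_\beta(v)} .
\end{equation}
For a kept block, choose vectors $y_{\beta,1},y_{\beta,2},\dots$ that form an $\F_\beta$-basis of $W_\beta/U_\beta$, and let $y_{\beta,0}=0$. Define
\[
X_{\beta,i}=\prod_{v\in y_{\beta,i}+U_\beta}v^{\sigma_\beta}\quad(i\ge1),\qquad\qquad X_{\beta,0}=\prod_{v\in(U_\beta\setminus0)/\F_\beta^*}v^{\sigma_\beta},
\]
omitting $X_{\beta,0}$ if $U_\beta=0$. Let $Z_{\beta,i}$ be corresponding formal variables. A \emph{basic form} is a variable $Z_{\beta,0}$, or a nonzero $\F_\beta$-linear combination of the $Z_{\beta,i}$ with $i\ge1$ for one block $\beta$.

The product $\prod_{v\in y+U_\beta}v$ is $\F_\beta$-linear in $y$, and $\sigma_\beta$ is a power of $p$. So by~\eqref{eq:product}, each $u_a$ is a product of basic forms with bounded integer exponents, evaluated at $Z=X$. Add these expressions as rational functions of $Z$, and remove all basic forms from the factorization of the sum. We are left with a polynomial $\Psi\in\F_q[Z]$ of bounded degree such that
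\begin{itemize}
\item no basic form divides $\Psi$;
\item $\Psi$ is homogeneous when $Z_{\beta,i}$ has weight $\deg X_{\beta,i}$;
\item $\Psi(X)=g\cdot H$, where $H$ is a product of linear forms.
\end{itemize}
Thus the terms $\mathfrak m(X)/H$, over the monomials $\mathfrak m$ of $\Psi$, form a spanning set for $g$. Call $\beta$ \emph{essential} if $\Psi$ depends on one of its variables. Our task is to find $U_\beta$ for the essential blocks.

We fix a bounded integer $C$ that exceeds $\deg\Psi$ and the number of variables, and for which all $\sigma_\beta|U_\beta|$ and all $\deg X_{\beta,i}$ lie in $[J/C,\,CJ]$.

\subsection{Finding the subgroups}

A \emph{frame} is a choice of a vector $\ell_{\beta,i}\in y_{\beta,i}+U_\beta$ for each variable $Z_{\beta,i}$. Let $Y$ be its $\F_q$-span, so that $|Y|\le q^C$. When the frame is linearly independent, we extend it to a basis of $\cV$ and regard $g$ as a polynomial in the frame vectors. Its coefficients are then polynomials in the remaining coordinates, which we identify with a basis of $\cV/Y$.

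The key fact is that one such coefficient exposes most of $U_\beta$.

\begin{claim}\label{clm:visible}
Let $\beta$ be essential, with $U_\beta\ne0$. There are a linearly independent frame and a nonzero coefficient $h$ of $g$ with the following property. For at least $9/10$ of the vectors $v\in U_\beta$, we have $v\notin Y$, and $v\bmod Y$ divides $h$ with multiplicity at least $\sigma_\beta/2$.
\end{claim}

\begin{claim}\label{clm:subgroup}
Let $U$ be a subgroup of a known $\F_p$-space of polynomial size. Given a subset $S$ of that space with $|S|=O(|U|)$ and $|S\cap U|\ge0.9|U|$, we can find $U$.
\end{claim}

We prove these claims after deducing the lemma.

\begin{proof}[Proof of Lemma~\ref{lem:tight}]
Let $\cV_0$ be the $\F_q$-span of the $W_\beta$ of the kept blocks. Then $|\cV_0|\le(2J)^{O(1)}$ and $g\in\F_q[\cV_0]$. The points $b\in\F_q^{n+1}$ for which $g(\x+sb)=g(\x)$ identically form a subspace of density at least $1/|\cV_0|$. We compute it by sampling points and testing this identity. Its annihilator $\cV_g$ is contained in $\cV_0$, and $g\in\F_q[\cV_g]$.

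Guess $\dim\cV_0$, and take any subspace of that dimension that contains $\cV_g$. Some automorphism of $\cV$ fixes $\cV_g$ pointwise and maps $\cV_0$ onto this subspace. It fixes $g$, so after applying it to the $u_a$ we may assume that $\cV_0$ is known. Vectors of $\cV_0$ can now be guessed.

For each essential $\beta$ with $U_\beta\neq0$, we guess $\sigma_\beta$, and the frame and monomial that give the coefficient $h$ of Claim~\ref{clm:visible}. We obtain a black box for $h$ by interpolation and factor it. Let $S$ be the set of $v\in\cV_0\setminus Y$ such that $v\bmod Y$ divides $h$ with multiplicity at least $\sigma_\beta/2$. Then
\[
|S|\;\le\;q\,|Y|\cdot\frac{2\deg g}{\sigma_\beta}\;=\;O(|U_\beta|),
\]
so Claim~\ref{clm:subgroup} finds $U_\beta$. We now guess $\Psi$, and the remaining data $\sigma_\beta$, $\F_\beta$ and $y_{\beta,i}$ of the essential blocks. Factoring $\Psi(X)$ gives $H$. We output the terms $\mathfrak m(X)/H$, which have height $O(J)$.
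\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:visible}]
Put $\Xi=(C+1)^C$, and let $\Theta$ be a bounded power of $C+1$ that is at least $\max(C^2,4q^{C+1})\cdot\Xi$. In Steps 1 and 2, we allow one block with nonzero $U$ to have one extra vector $y_{\beta,i}$, with $W_\beta$ enlarged to its $\F_\beta$-span with this vector. The polynomial $\Psi$ does not depend on the extra variable. We use $\iota$ for an index pair, and $\sigma_\iota$ for the exponent $\sigma$ of its block.

\paragraph{Step 1: Random frames are good.}
Say that $\beta'$ is \emph{much smaller} than $\beta$ if $\dim U_{\beta'}\le\dim U_\beta-R/2$. For a frame, let $Y_\beta$ be the $\F_q$-span of the frame vectors from the blocks that are not much smaller than $\beta$. The frame is \emph{good} if it is linearly independent and, for each kept $\beta$, the set $Y_\beta\cap W_\beta$ is the $\F_\beta$-span of the vectors $\ell_{\beta,i}$.

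Choose the frame uniformly at random. Consider a combination defining a vector of $Y_\beta$ that has a coefficient $c\ne0$ on some $\ell_{\beta',i}$, where $\beta'\ne\beta$ or $c\notin\F_\beta$. Given the other frame vectors, it is uniform on a coset of $U_{c\beta'}$, and $c\beta'\ne\beta$. By Claim~\ref{clm:blocks}, it lies in $W_\beta$ with probability at most $q\,p^{B_0-R/2}$.

Similarly, a nontrivial combination that involves a block with nonzero $U$ vanishes with probability at most $p^{-R}$. The frame vectors of the block with $U=0$ are independent by construction. A union bound shows that the frame is good except with probability $\eta:=q^{-C}/20$.

\paragraph{Step 2: A good frame realizes any weighting of the variables.}
Give each frame vector $\ell_\iota$ a weight $\omega_\iota>0$, and give the other coordinates weight $0$. For a polynomial, let $\val$ be the least weight of its monomials, and let its \emph{initial part} be the sum of the terms of that weight. Initial parts are multiplicative. A linear form outside $Y$ has $\val=0$. For a nonzero form in $Y$, $\val$ is the least weight of a frame vector that occurs in it.

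We claim that, for any targets $\vartheta_\iota\in[1,\Theta]$, there are weights with
\begin{equation}\label{eq:weights}
\vartheta_\iota/q\;\le\;\sigma_\iota\omega_\iota\;\le\;\vartheta_\iota\qquad\text{and}\qquad \vartheta_\iota\;\le\;\val(X_\iota)\;\le\;\vartheta_\iota+\tfrac1{3C}.
\end{equation}
Consider first the factors of $X_{\beta,i}$ that lie in $Y_\beta$. By goodness, for $i=0$ the only one is $\ell_{\beta,0}$, up to a scalar. For $i\ge1$ they are the $\ell_{\beta,i}+c\,\ell_{\beta,0}$ with $c\in\F_\beta$. Their contributions to $\val(X_{\beta,0})$ and $\val(X_{\beta,i})$ are
\[
\sigma_\beta\,\omega_{\beta,0}\qquad\text{and}\qquad\sigma_\beta\big(\omega_{\beta,i}+(|\F_\beta|-1)\min(\omega_{\beta,i},\omega_{\beta,0})\big).
\]
If $U_\beta=0$, the latter is just $\sigma_\beta\omega_{\beta,i}$. We choose $\omega_{\beta,0}$, and then each $\omega_{\beta,i}$, so that these contributions equal the targets. This gives the first part of~\eqref{eq:weights}.

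Any other factor in $Y$ involves a frame vector of a much smaller block $\beta'$. It contributes at most $\sigma_\beta\Theta/\sigma_{\beta'}\le C^2\Theta p^{-R/2}$. There are at most $q^C$ such factors, and~\eqref{eq:weights} follows.

Suppose that the $\vartheta$-weights of the monomials of $\Psi$ differ pairwise by at least $1$, and let $\mathfrak m$ be the lightest monomial. By~\eqref{eq:weights}, the initial part of $\Psi(X)$ is a nonzero multiple of that of $\mathfrak m(X)$. Moreover, $\val(\Psi(X))$ is within $1/3$ of the $\vartheta$-weight of $\mathfrak m$.

\paragraph{Step 3: The factor $H$ is thin on every coset of $U_\beta$.}
Fix $y\in\cV$. We show that, for all but an $\eta$ fraction of $v\in U_\beta$, the vector $y+v$ is nonzero and has multiplicity at most $\sigma_\beta/(2q^C)$ in $H$.

We may assume that $y+U_\beta=y_\iota+U_\beta$ for an index $\iota$ of the block $\beta$. If $y\in U_\beta$, take $\iota=(\beta,0)$. If $y\in W_\beta\setminus U_\beta$, change the basis of $W_\beta/U_\beta$. If $y\notin W_\beta$, use it as the extra vector. In each case, $Z_\iota$ does not divide $\Psi$.

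By Step 1, for all but an $\eta$ fraction of $v$, there is a good frame with $\ell_\iota=y+v$. Take $\vartheta_\iota=\Theta$, and let the other targets be distinct powers $(C+1)^j$ with $0\le j<C$. The monomials of $\Psi$ then have distinct integer weights. Some monomial avoids $Z_\iota$, and its weight is less than $\Xi$. So $\val(\Psi(X))\le2\Xi$. The multiplicity of $\ell_\iota$ in $\Psi(X)$ is therefore at most
\[
\frac{2\Xi}{\omega_\iota}\;\le\;\frac{2q\,\Xi\,\sigma_\beta}{\Theta}\;\le\;\frac{\sigma_\beta}{2q^C}.
\]

\paragraph{Step 4: The coefficient.}
Return to the original variables. Fix a good frame, and a variable $Z_{\iota_0}$ of the block $\beta$ on which $\Psi$ depends. Take
\[
\vartheta_\iota\;=\;C\,\Xi\cdot\frac{\deg X_\iota}{J}-(C+1)^{j(\iota)},
\]
where the $j(\iota)\in\{0,\dots,C-1\}$ are distinct and $j(\iota_0)$ is the largest. These targets lie in $[1,\Theta]$. Since $\Psi$ is homogeneous, its monomials have weights that differ by nonzero integers. The lightest monomial $\mathfrak m$ has the largest exponent of $Z_{\iota_0}$, and this exponent is positive.

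For a product $F$ of linear forms, let $\overline F$ be the product of the residues modulo $Y$ of its factors outside $Y$. The initial part of $F$ is $\overline F$ times a polynomial in the frame vectors. Taking initial parts in $\Psi(X)=gH$ shows that the initial part of $g$ is
\[
h\;=\;\overline{\mathfrak m(X)}\,\big/\,\overline H
\]
times a polynomial in the frame vectors. So, up to a scalar, $h$ is a coefficient of $g$.

Let $v\in U_\beta\setminus Y$. The form $\ell_{\iota_0}+v$ divides $X_{\iota_0}$ with multiplicity $\sigma_\beta$, and its residue is $v\bmod Y$. The multiplicity of $v\bmod Y$ in $\overline H$ is the sum, over $y\in Y$, of the multiplicities of $y+v$ in $H$. By Step 3, this sum is at most $\sigma_\beta/2$ for all but a $q^C\eta=1/20$ fraction of $v$. Finally, less than $1/20$ of $U_\beta$ lies in $Y$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:subgroup}]
Guess $|U|$, and let $S_1=\{z:|S\cap(S+z)|\ge|U|/2\}$. Then $U\subseteq S_1$, and $|S_1|\le2|S|^2/|U|\le A|U|$ for a constant $A$. Call a coset of $U$ \emph{heavy} if at least half of it lies in $S_1$. There are at most $2A$ heavy cosets.

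Choose random $v_1,\dots,v_r\in U$, with $r=\lceil\log_2 4A\rceil$, and let $S_2=S_1\cap\bigcap_j(S_1+v_j)$. This set contains $U$. In expectation, at most $2^{-r}A|U|\le|U|/4$ of its elements lie outside the heavy cosets. We guess vectors $v_j$ that achieve this bound.

Now let $S_3=\{z:|S_2\cap(S_2+z)|\ge|U|\}$, which again contains $U$. Every $z\in S_3$ is a difference of two elements of heavy cosets, since at most $|U|/2$ of its representations as a difference in $S_2$ use other elements. So $S_3$ meets at most $4A^2$ cosets, and $U$ has codimension at most $4A^2$ in the $\F_p$-span of $S_3$. We guess linear functionals that cut out $U$ from this span.
\end{proof}

\section{Wrapping up the proof}

\begin{theorem}\label{thm:induction}
Let $f$ be a nonzero polynomial that is a sum of at most $k$ terms of height at most $\Delta$. Given $\Delta$ and a black box for $f$, we can find a spanning set for $f$ whose terms have height $O(\Delta)$.
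\end{theorem}

\begin{proof}
We use induction on $k$, and guess which case of Lemma~\ref{lem:split} holds. Suppose the sum is $(M,1)$-tight, as it always is for $k=1$. We factor $f$, apply Lemma~\ref{lem:tight} to its core, and multiply the resulting terms by the linear factors of $f$.

Otherwise, we find the terms $S_\mu$ and the black boxes of Lemma~\ref{lem:split}. The induction hypothesis gives a spanning set for each $\core(c_\mu)$, and Lemma~\ref{lem:tight} gives one for each $\core(N_\mu)$. Multiply $S_\mu$ by one element from each of these two sets, in all possible ways. Over all $\mu$, these products form a spanning set for $f$.

The recursion has depth at most $k$ and makes $O(1)$ calls. So there are $O(1)$ guesses in total, the success probability is $\Omega(1)$, and every black box runs in polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first test whether $f=0$. If not, we run the algorithm of Theorem~\ref{thm:induction} with $\Delta=d$ on every sequence of guesses, stopping any run that exceeds its time or size bounds. We repeat this a sufficiently large constant number of times.

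For each set of terms produced, we try all $O(1)$ of its $\F_q$-linear combinations, and compare each with $f$ at polynomially many random points of $\F^n$. With probability at least $2/3$, some combination equal to $f$ is found and no wrong one is accepted. Putting it over a common denominator gives $H,T'_1,\dots,T'_K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $r$ be the least integer larger than $d$ of the form $q^j-1$. Work in a large enough extension that contains the $r$-th roots of unity, and pick a point $\mathbf a$ with $H(\mathbf a)\ne0$. Up to a scalar, $H(\mathbf a+z\x)$ is a product of factors $1+z\ell(\x)$. Modulo $z^r$, the inverse of such a factor is $\prod_{\zeta^r=1,\ \zeta\ne1}(1+\zeta z\ell(\x))$.

So $f(\mathbf a+z\x)$ agrees modulo $z^{d+1}$ with a sum of $K$ products of $O(d^2)$ factors, each affine in $\x$ and in $z$. The sum of the coefficients of $z^0,\dots,z^d$ is $f(\mathbf a+\x)$. By interpolation, it is a linear combination of $O(d^2)$ specializations of $z$.
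\end{proof}

\section{Discussion}

\subsection{Proper reconstruction ?}
We do not know how to output a $\SPS(k)$ circuit in polynomial time. The denominator appears because we discard linear factors during the recursion. A block can be needed to make each gate a polynomial without being essential, and our algorithm never finds such a block. The top fan-in grows because we reconstruct $c_\mu$ and $N_\mu$ separately. On the other hand, Theorem~\ref{thm:induction} applies equally well when the gates of the unknown circuit have denominators.

\subsection{Larger fields and larger top fan-in ?}
The exponent of the running time grows very quickly with $k$ and $q$, mainly through Theorem~\ref{thm:GS} and Claim~\ref{clm:blocks}, and we have not tried to optimize it. The operator $P_1$ raises degrees by $q-1$, so the method gives nothing once $q$ exceeds $d$. A running time of $(nd\log q)^{O_k(1)}$ would seem to need a new idea.

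\appendix

\section{Proofs of the two auxiliary lemmas}\label{sec:appendix}

\subsection*{Relations on a generic subspace}

\begin{proof}[Proof of Lemma~\ref{lem:generic}]
Write $\x^{(r)}=\y_0+s_1\y_1+\cdots+s_r\y_r$. Call a triple $(I,r,\lambda')$ \emph{feasible} if there is a nontrivial relation $\sum_{\mu\in I}a_\mu N_\mu(\x^{(r)})=0$, where the $a_\mu$ are polynomials in $s_1,\dots,s_r$ of degree at most $\lambda'$ over $\F_q(\y_0,\dots,\y_r)$. This is a linear condition, so allowing a larger field of coefficients changes nothing. Dividing by a power of $s_r$ and then setting $s_r=0$ shows that $(I,r-1,\lambda')$ is also feasible.

Suppose that $([m],m+1,\lambda)$ is feasible. As long as we can, we replace the current triple $(I,r,\lambda')$ by a feasible triple $(I',r-1,2\lambda')$ with $I'\subsetneq I$. At the end, $r\ge|I|+1$ and $\lambda'\le2^m\lambda$.

For $r'\in\{r-1,r\}$, every nontrivial relation for $(I,r',\lambda')$ has full support. Any two such relations are proportional, since otherwise we could eliminate an index and continue the process. Fix $\nu\in I$. The vector of ratios $\rho^{(r')}=(a_\mu/a_\nu)_{\mu\in I}$ is then uniquely determined.

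Eliminate $\y_0$, and view $\rho^{(r')}$ as a function of $\x^{(r')}$, $\y_1,\dots,\y_{r'}$ and $\mathbf s$. For new indeterminates $s'_l$, the substitution $s_l\mapsto s_l+s'_l$, $\y_0\mapsto\y_0-\sum s'_l\y_l$ fixes $\x^{(r')}$ and maps relations to relations. By uniqueness, $\rho^{(r')}$ does not depend on $\mathbf s$. Setting $s_r=0$ in a relation that is not divisible by $s_r$ now gives
\[
\rho^{(r)}(\x^{(r-1)},\y_1,\dots,\y_r)\;=\;\rho^{(r-1)}(\x^{(r-1)},\y_1,\dots,\y_{r-1}).
\]
So $\rho^{(r)}$ does not depend on $\y_r$. By symmetry, it depends on none of $\y_1,\dots,\y_r$. Thus it is a vector $\rho$ over $\F_q(\x)$, and $\sum_{\mu\in I}\rho_\mu N_\mu=0$.

The map $\y_0\mapsto\x^{(r)}$ is an automorphism of $\F_q[\y,\mathbf s]$. By Gauss's lemma, coprime polynomials in $\x$ therefore remain coprime in $\F_q(\y)[\mathbf s]$, and they keep their degrees. Hence the numerator and denominator of each $\rho_\mu$ have degree at most $\lambda'$. Clearing denominators gives a relation of degree at most $m2^m\lambda$, a contradiction.
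\end{proof}

\subsection*{From lists to black boxes}

This is the local list decoder of Sudan, Trevisan and Vadhan~\cite{STV01}, applied to a rational function.

\begin{proof}[Proof of Lemma~\ref{lem:lists}]
Write $h=A/B$ in lowest terms, with degrees at most $\Delta'=O(\Delta)$, and let $\Lambda$ bound the size of the lists. Choose a random $\x_0\in\F^n$ and guess $h(\x_0)$. On input $\mathbf z$, run the procedure at all points of the line through $\x_0$ and $\mathbf z$. Let $\mathcal R$ be the set of rational functions on this line, with numerator and denominator of degree at most $\Delta'$, whose values lie in the lists at half of the points or more.

Following~\cite{Sud97}, interpolate a nonzero $Q(s,y)$ with $\deg_sQ\le|\F|/4$ and $\deg_yQ\le4\Lambda$ that vanishes on all the listed pairs. Since $|\F|/4+4\Lambda\Delta'<|\F|/2$, every member of $\mathcal R$ is a root of $Q$ in the variable $y$. So $|\mathcal R|\le4\Lambda$, and we compute $\mathcal R$ by factoring $Q$. Select the member that takes the guessed value at $\x_0$. Write it in lowest terms with denominator $1$ at $\x_0$, and output its numerator and denominator at $\mathbf z$.

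Suppose that $\x_0$ and $\mathbf z$ are uniform. By Markov's inequality, the restriction of $h$ is in $\mathcal R$ with probability at least $0.98$. Given the line and the lists, $\x_0$ is uniform on the line. So the probability that $B(\x_0)=0$, or that another member of $\mathcal R$ agrees with $h$ at $\x_0$, is $O(\Lambda\Delta'/|\F|)$. The resultant of the restrictions of $A$ and $B$ is a nonzero polynomial in $(\x_0,\mathbf z)$. So these restrictions are coprime except with probability $O(\Delta'^2/|\F|)$.

Hence the output is $\big(A(\mathbf z)/B(\x_0),\,B(\mathbf z)/B(\x_0)\big)$ with probability at least $0.97$. For at least $2/3$ of the points $\x_0$, it is therefore correct with probability at least $0.9$ over $\mathbf z$. Self-correction of polynomials along random lines~\cite{GS92}, followed by repetition, gives black boxes for $A$ and $B$.
\end{proof}

\end{document}
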